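\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Gauss curvature flow generated by peeling a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\subset\R^d$, $d\ge2$, be a convex body. Delete from $A\cap\eps\Z^d$ the
vertices of its convex hull, and repeat. We prove that, as $\eps\to0$, the
resulting layers converge to the affine Gauss curvature flow
$\dot x=-c_dK^{1/(d+1)}\,{\rm n}$, where one step takes time $\eps^{2d/(d+1)}$
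and $c_d>0$ depends only on $d$. Unbounded convex sets are covered too.
For $d=2$ this is the grid peeling conjecture of Eppstein, Har-Peled and
Nivasch. The proof combines a discrete mass estimate for the Gauss map with
recurrence in the space of lattices. It follows that the number of layers of
$\{1,\ldots,N\}^d$ is asymptotic to a constant multiple of $N^{2d/(d+1)}$, and
that the layers and their normals converge to a Gauss mass transport.
\end{abstract}

\maketitle

\section{Introduction}

We show in this paper that a Gauss curvature flow arises from a purely
combinatorial ordering of lattice points. Take the points of $\eps\Z^d$ in a
convex set, delete the vertices of their convex hull, and repeat. In the limit
$\eps\to0$, after a change of the time scale, the layers move by the law
\begin{equation}\label{flow}
\dot x=-K^{1/(d+1)}\cdot{\rm n},
\end{equation}
where $K$ is the Gauss curvature and ${\rm n}$ is the outer unit normal. The
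result joins two subjects: transport of measures along families of convex
hypersurfaces, and convex layers of finite sets.

Bogachev and Kolesnikov \cite{BK} considered probability measures
$\mu=\varrho_0\,dx$ on a convex body and $\nu=\varrho_1\,dx$ on a ball, both
equivalent to Lebesgue measure. They constructed an essentially unique mapping
$T=\varphi\cdot{\rm n}$ taking $\mu$ to $\nu$, where $\varphi$ has convex
sub-level sets and ${\rm n}$ is their Gauss map. For smooth $\varphi$ one has
$$
\varrho_0=\varrho_1(T)\,|\nabla\varphi|\,\varphi^{d-1}K,
$$
so the level sets follow a Gauss curvature flow. Their proof of uniqueness
compares two families of convex sets through the masses swept by points with
equal normals. Kolesnikov \cite{Kol} derived from this transport a parabolic
maximum principle. Flows by powers of $K$ go back to Firey \cite{Firey}; for
their asymptotic behavior see \cite{BCD}. The power in (\ref{flow}) is the one
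for which the flow commutes with volume preserving affine maps. This flow was
studied by Sapiro and Tannenbaum \cite{ST} in the plane and by Andrews
\cite{And} in all dimensions.

A finite set carries a canonical structure of the same type, namely its convex
layers together with their normal cones. Such layers have long been used to order
multivariate data \cite{Bar}. For independent random points, Dalal \cite{Dal}
found the order of the number of layers, and Calder and Smart \cite{CS} proved
that the layers converge to (\ref{flow}) with a weight given by the density.
A lattice has neither the independence nor the affine invariance in law on which
their proof rests. Har-Peled and Lidick\'y \cite{HL} showed that the
$N\times N$ grid has of the order of $N^{4/3}$ layers. Eppstein, Har-Peled and
Nivasch \cite{EHN} conjectured, on the basis of experiments, that the peeling of
any planar convex region converges to (\ref{flow}). Rote, R\"uber and Saghafian
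\cite{RRS} proved this for parabolas with a vertical axis and computed the
constant relating the two time scales. For $d\ge3$ the number of layers of
$\{1,\ldots,N\}^d$ was known to be at least of order $N^{2d/(d+1)}$ \cite{AHPY}
and at most of order $N^2$ \cite{DV}. To our knowledge, convergence has not been
proved before for any bounded set, even in the plane.

We prove the conjecture, and its analog in every dimension, for all convex sets
with interior points. The difficulty is that the local behavior of peeling
depends on the arithmetic of the normal direction. There are three steps.
First, some paraboloids are invariant under a large group of automorphisms of
$\Z^d$, as was used in \cite{RRS} for $d=2$, and so they have a well-defined
speed. Second, near most normals a smooth hypersurface looks, at some
intermediate scale, like many periods of one of these paraboloids. This comes
from mixing in the space of lattices; compare the treatment of lattice points
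near a parabola in \cite{EM}. Third, the remaining normals do little harm.
We compare the layers with all small translates of a smooth solution at once,
and we bound the volume of the set of translates lost at each step by the
measure of the exceptional normals. This is a discrete counterpart of the mass
comparison in \cite{BK}, \cite{Kol} and of the parabolic Alexandrov--Bakelman
estimate \cite{Tso}. Estimates of the latter type play a similar role in
stochastic homogenization \cite{CSW}.

Section 2 treats convex bodies and Section 3 unbounded sets. In Section 4 we
deduce the convergence of the discrete Gauss maps and the asymptotics of the
number of layers.

\section{Main result}

The dimension $d\ge2$ is fixed. We write $x=(x',x_d)\in\R^{d-1}\times\R$, denote
by $B_r$ the closed ball of radius $r$ about the origin, and by $|E|$ the volume
of $E$. A convex body is a compact convex set with interior points. The letter
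$C$ stands for positive constants, which depend only on the dimension until
stated otherwise.

For $Y\subset\R^d$ set
$$
PY=\{x\in Y\colon\ x\in\conv(Y\setminus\{x\})\}.
$$
The operation $P$ preserves inclusions and commutes with invertible affine maps.
If $Y$ is the intersection of a lattice $\Gamma$ with a convex set, then
$P^kY=\Gamma\cap\conv P^kY$ for all $k$. If $Y$ is finite and
$x\in Y\setminus PY$, some closed half-space meets $Y$ only at $x$. If
$x\in PY$, every closed half-space containing $x$ contains another point of $Y$.

We use the following theorem of Andrews \cite{And}. For every convex body $A$
there is a unique smooth family $A_t$, $0<t<t_A$, of convex bodies with smooth
boundaries of positive curvature which move by (\ref{flow}), tend to $A_0=A$ in
the Hausdorff metric as $t\to0$, and shrink to a point $x_A$ as $t\to t_A$.
The flow preserves inclusions, commutes with volume preserving affine maps, and
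satisfies $(\lambda A)_{\lambda^{2d/(d+1)}t}=\lambda A_t$. Since the bodies are
strictly nested, the arrival time
$$
u(x)=\sup\{t\colon\, x\in A_t\},\quad x\in A,
$$
is continuous and vanishes on $\partial A$. We extend it by zero outside $A$.

Given $\eps>0$, put
$$
\Lambda=\eps\Z^d,\quad \tau=\eps^{2d/(d+1)},\quad X_k=P^k(A\cap\Lambda),\quad
\ell(x)=\max\{k\colon\, x\in X_k\}.
$$
Note that $\tau^{(d+1)/2}=\eps^d$.

\begin{theorem}\label{main}
There is a constant $c_d\in(0,\infty)$ such that, for every convex body
$A\subset\R^d$,
\begin{equation}\label{conv}
\lim_{\eps\to0}\ \max_{x\in A\cap\Lambda}\bigl|c_d\,\tau\,\ell(x)-u(x)\bigr|=0.
\end{equation}
In particular, if $\eps\to0$ and $c_d\tau k\to t\in[0,t_A)$, then
$\conv X_k\to A_t$ in the Hausdorff metric.
\end{theorem}

We begin with two bounds showing that $\tau$ is the correct time step. The first
uses Minkowski's theorem on lattice points as in \cite{BL}.

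\begin{lemma}\label{slow}
Let $\Gamma$ be a lattice in $\R^m$, $m\ge1$, let $B=-B$ be a convex body in
$\R^m$, and let $k\ge1$. If $0\notin P^k(B\cap\Gamma)$, then
$|B|\le Ck^{(m+1)/2}\det\Gamma$.
\end{lemma}

\begin{proof}
By John's theorem and affine invariance we may assume that $B=B_1$. Put
$\delta=1/(2k)$ and $r_i=1-i\delta$. Let $i<k$, let
$x\in\Gamma\cap B_{r_{i+1}}$, and let $e$ be a unit vector parallel to $x$.
For $v$ in the cylinder
$$
|\langle v,e\rangle|\le\delta/2,\qquad |v-\langle v,e\rangle e|\le\sqrt\delta/2
$$
we have $|x+v|^2\le(r_i-\delta/2)^2+\delta/4\le r_i^2$. The volume of the
cylinder is at least $k^{-(m+1)/2}/C$. If it exceeds $2^m\det\Gamma$, the
cylinder contains a nonzero $v\in\Gamma$, and $x$ is the midpoint of two points
$x\pm v$ of $\Gamma\cap B_{r_i}$. In this case
$\Gamma\cap B_{r_{i+1}}\subset P(\Gamma\cap B_{r_i})$ for all $i<k$, whence
$0\in P^k(B\cap\Gamma)$.
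\end{proof}

\begin{lemma}\label{fast}
If $Y\subset\Lambda$ lies in a ball of radius $r\ge\eps$, then $P^kY$ is empty
for $k\ge C(r/\eps)^{2d/(d+1)}$.
\end{lemma}

\begin{proof}
After scaling and translating, $\eps\le1$ and $Y\subset B_1$ lies in a translate
of $\Lambda$. Let $\theta,\xi$ be independent uniformly distributed unit vectors.
While $P^kY\ne\emptyset$, let $h_k$ be its support function and
$w_k=\mathbb{E}h_k(\theta)\in[0,1]$. Let $\Delta(\theta)$ be the diameter of the
cap $\{x\in P^kY\colon\,\langle x,\theta\rangle\ge h_k(\theta)-\tau\}$. For
$x_1,x_2$ in this cap,
$$
h_k(\theta+\sqrt\tau\,\xi)\ge h_k(\theta)-\tau
+\sqrt\tau\max(\langle x_1,\xi\rangle,\langle x_2,\xi\rangle).
$$
The vector $\theta+\sqrt\tau\,\xi$ has a rotation invariant law and mean length
at most $1+\tau$. Averaging in $\xi$ and then in $\theta$, we get
$(1+\tau)w_k\ge w_k-\tau+\sqrt\tau\,\mathbb{E}\Delta/C$. Hence
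$\Delta\le C_0\sqrt\tau$ with probability at least $3/4$, where $C_0=C_0(d)$.

The expected number of $v\in\Lambda$ with $|v|\le C_0\sqrt\tau$ and
$|\langle v,\theta\rangle|\le\tau$ is at most
$$
1+\sum_{v\in\Lambda,\ 0<|v|\le C_0\sqrt\tau}\frac{C\tau}{|v|}
\le 1+\frac{C\tau}{\eps}\Bigl(\frac{\sqrt\tau}{\eps}\Bigr)^{d-1}=1+C.
$$
So, with probability at least $1/2$, the cap has at most $N_0=N_0(d)$ points.
Each step deletes one of these points as long as any remain. Therefore
$w_{k+N_0}\le w_k-\tau/2$ unless $P^{k+N_0}Y$ is empty, and the process ends
within $C/\tau$ steps.
\end{proof}

Next we consider periodic paraboloids.

\begin{lemma}\label{periodic}
Let $H\ge2$ be an even integer, $G(x)=x_d-|x'|^2/(2H)$, and
$Q=\Z^d\cap\{G\ge0\}$. There is $v_H\ge0$ such that, for all $k\ge0$,
$$
\Z^d\cap\{G\ge kv_H+dH\}\subset P^kQ\subset\{G\ge kv_H-2dH\}.
$$
The numbers $c(H)=v_HH^{(d-1)/(d+1)}$ are bounded.
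\end{lemma}

\begin{proof}
The affine maps
$$
\sigma_\xi(x)=\bigl(x'+H\xi,\ x_d+\langle\xi,x'\rangle+H|\xi|^2/2\bigr),
\quad \xi\in\Z^{d-1},
$$
preserve $\Z^d$ and $G$, hence also $P^kQ$. Since $Q+e_d\subset PQ\subset Q$,
the set $P^kQ$ is nonempty and contains $P^kQ+e_d$. Let $a_k$ be the largest
integer with $P^kQ\subset\{G\ge a_k\}$, and choose $y\in P^kQ$ with
$G(y)<a_k+1$. For any $x\in\Z^d$, the point $x'$ lies in a cube of side $H$ with
vertices of the form $y'+H\xi$. The convex hull of the corresponding points
$\sigma_\xi(y)$ contains a point over $x'$ at which $G\le G(y)+(d-1)H/8$.
Consequently $x\in P^kQ$ if $G(x)\ge a_k+dH$. Thus
$$
Q+(a_k+dH)e_d\subset P^kQ\subset Q+a_ke_d.
$$
Applying $P^l$, we obtain $a_k+a_l\le a_{k+l}\le a_k+a_l+2dH$. By Fekete's lemma,
$v_H=\lim a_k/k$ exists and $kv_H-2dH\le a_k\le kv_H$. This gives the inclusions.

For a positive integer $h$, the set $\{G\ge0\}$ contains the cylinder
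$|x'|\le\sqrt{hH}$, $|x_d-h|\le h/2$. By Lemma \ref{slow}, $he_d\in P^kQ$ for
$k=\lfloor hH^{(d-1)/(d+1)}/C\rfloor$. So $h\ge kv_H-2dH$, and letting
$h\to\infty$ we find $c(H)\le C$.
\end{proof}

Fix an infinite set $\mathcal S$ of even positive integers along which $c(H)$
converges to some $c_*\in[0,\infty)$. We shall prove (\ref{conv}) with
$c_d=c_*$. Put
$$
F(x)=x_d-|x'|^2/2,\qquad D_\lambda x=(\lambda x',\lambda^2x_d),
$$
and, for $M\ge1$,
$$
\Gamma_{H,M}=H^{-1}D_M^{-1}\Z^d,\qquad j=j(H,M)=M^2H^{2d/(d+1)}.
$$
One has $F(H^{-1}D_M^{-1}x)=G(x)/(HM^2)$. Applying Lemma \ref{periodic} to a
vertical translate of $Q$, we obtain for each $q\in\R$ a set
$Q_0\subset\Gamma_{H,M}$ such that, for all $k$,
\begin{equation}\label{model}
\Gamma_{H,M}\cap\Bigl\{F\ge q+\frac{c(H)k}{j}+\frac C{M^2}\Bigr\}
\subset P^kQ_0\subset\Bigl\{F\ge q+\frac{c(H)k}{j}-\frac C{M^2}\Bigr\}.
\end{equation}
The next two lemmas allow us to use these sets as local barriers.

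\begin{lemma}\label{local}
For every $R>0$ there is $R'>R$ with the following property. Let $\Gamma$ be a
lattice meeting every ball of radius $1/2$, and let $Y,Y'\subset\Gamma$. Suppose
that $Y$ lies in a convex set $E$ with $F\ge-R$ on $E\cap B_{R'}$, and that
$$
Y\cap B_{R'}\subset Y',\qquad \Gamma\cap B_{R'}\cap\{F\ge R\}\subset Y'.
$$
Then $(PY)\cap B_R\subset PY'$.
\end{lemma}

\begin{proof}
Suppose that $x\in(PY)\cap B_R$ and $x\notin PY'$. Since $x\in Y'$, there is a
closed half-space $\Pi$ with $\Pi\cap Y'\cap B_{R'}=\{x\}$. It contains another
point of $Y$, which must lie outside $B_{R'}$. Hence $E\cap\Pi$ contains a
segment $[x,x+v]$ with $|x+v|=R'$. From $F(x+v)\ge-R$ and $|F(x)|\le R$ we get
$$
v_d\ge|v'|^2/2-R|v'|-2R.
$$
So, as $R'\to\infty$, we have $v_d\to\infty$ and $|v'|=O(\sqrt{v_d})$, uniformly
in the remaining data. Moreover,
$$
F(x+v/2)=F(x)+\frac{v_d}2-\frac{\langle x',v'\rangle}2-\frac{|v'|^2}8
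\ge\frac{v_d}4-O(\sqrt{v_d}).
$$
For large $R'$, the unit ball about $x+v/2$ therefore lies in
$B_{R'}\cap\{F\ge R\}$ and does not contain $x$. Its intersection with $\Pi$
contains a ball of radius $1/2$, hence a point of $\Gamma$. This point belongs to
$Y'$, which contradicts the choice of $\Pi$.
\end{proof}

\begin{lemma}\label{barrier}
Suppose that either {\rm(i)} $a>1$ and $0<b<c_*$, or {\rm(ii)} $0<a<1$ and
$b>c_*$. Put $F_s(x)=x_d-a|x'|^2/2-bs$. There are $R',M,H_0,\eta>0$ for which the
following holds. Let $H\in\mathcal S$, $H\ge H_0$, $\Gamma=\Gamma_{H,M}$,
$N=\lfloor j\rfloor$ and $s_k=(k-N)/j$. Let $Y_0\subset\Gamma$, $Y_k=P^kY_0$, and
let $E_0,\ldots,E_{N-1}$ be convex sets with
\begin{equation}\label{close}
B_{R'}\cap\{F_{s_k}\ge\eta\}\subset B_{R'}\cap E_k\subset\{F_{s_k}\ge-\eta\}.
\end{equation}
In case {\rm(i)}, if $Y_k\subset E_k$ for all $k<N$, then $0\notin Y_N$.
In case {\rm(ii)}, if $E_k\cap\Gamma\subset Y_k$ for all $k<N$, then $0\in Y_N$.
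\end{lemma}

\begin{proof}
Put $\delta=|b-c_*|/4$, $\eta=\delta/2$, $R_0=b+c_*+3\delta$. As $a\ne1$, we can
choose $R\ge R_0$ such that
\begin{equation}\label{far}
|x|>R,\ \ \min(F(x),F_0(x))\ge-R_0\quad\Longrightarrow\quad\max(F(x),F_0(x))>R_0.
\end{equation}
Take $R'$ from Lemma \ref{local}. Set $q_k=c_*s_k+2\delta$ in case (i) and
$q_k=c_*s_k-2\delta$ in case (ii). If $M$ and $H_0$ are large, then $\Gamma$ meets
every ball of radius $1/2$, we have $-1\le s_0\le-3/4$, and (\ref{model})
provides sets $Q_k=P^kQ_0$ with
$$
\Gamma\cap\{F\ge q_k+\eta\}\subset Q_k\subset\{F\ge q_k-\eta\},\quad 0\le k\le N.
$$

(i) Here $F\ge F_0$. We show by induction that $Y_k\cap B_{R'}\subset Q_k$ for
$k\le N$. For $k=0$ this follows from (\ref{close}) and $q_0\le bs_0-\delta$.
Assume it for some $k<N$, and let $x\in Y_{k+1}\cap B_{R'}$. If $|x|\le R$, then
$x\in Q_{k+1}$ by Lemma \ref{local} with $Y=Y_k$, $E=E_k$, $Y'=Q_k$. If $|x|>R$,
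then $x\in E_k$ gives $F_0(x)\ge-R_0$. So $F(x)>R_0\ge q_{k+1}+\eta$ by
(\ref{far}), and again $x\in Q_{k+1}$. Since $q_N-\eta>0$, we have
$0\notin Q_N$, hence $0\notin Y_N$.

(ii) Here $F_s\ge F_0\ge F$ for $s\le0$. We show that
$Q_k\cap B_{R'}\subset Y_k$ for $k<N$. For $k=0$ this follows from
(\ref{close}) and $q_0\ge bs_0+\delta$. Assume it for some $k<N$, and let
$x\in Q_{k+1}\cap B_{R'}$. If $|x|\le R$, then $x\in Y_{k+1}$ by Lemma
\ref{local} with $Y=Q_k$, $E=\{F\ge-R\}$, $Y'=Y_k$. If $|x|>R$ and $k+1<N$, then
$F(x)\ge-R_0$, so $F_0(x)>R_0\ge\eta$ by (\ref{far}), and
$x\in E_{k+1}\cap\Gamma\subset Y_{k+1}$. The last step of this argument gives
$Q_N\cap B_R\subset Y_N$. Since $q_N+\eta<0$, we have $0\in Q_N$.
\end{proof}

We now compare the layers with a smooth solution. Let $L_t$, $0\le t\le t_1$, be
a smooth family of convex bodies of positive curvature moving with velocity
$-cK^{1/(d+1)}{\rm n}$, where $c>0$ and $c\ne c_*$. We speak of the \emph{outer
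case} if $c<c_*$ and of the \emph{inner case} if $c>c_*$. Up to the end of
Proposition \ref{compare}, constants may depend on this family, and $\eps$ is
small.

Let $h_t$ be the support function of $L_t$, and let $x_t(\theta)$ be the boundary
point with outer unit normal $\theta$. Put
$$
S(\theta,\sigma)=\{v\colon\ |v|\le\sqrt\sigma,\ |\langle v,\theta\rangle|\le\sigma\}.
$$
For $\sigma\le1$ the volume of this set is comparable to $\sigma^{(d+1)/2}$. The
principal curvatures and the speed of $L_t$ lie between positive constants.
Comparison with outer and inner tangent balls shows that, for small
$\sigma,s\ge0$ with $s\le t$,
\begin{gather}
\{x\in L_t\colon\ \langle x,\theta\rangle\ge h_t(\theta)-\sigma\}
\subset x_t(\theta)+S(\theta,C\sigma),\label{cap}\\
x_t(\theta)-\sigma\theta+S(\theta,(\sigma+s)/C)\subset L_{t-s}.\label{box}
\end{gather}

Fix $r>0$. For $k\le t_1/\tau$ consider the decreasing Borel sets of translations
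\begin{align*}
Z_k&=\{z\in B_r\colon\ X_i\subset L_{i\tau}+z\ \hbox{ for all } i\le k\}
&&\hbox{(outer case)},\\
Z_k&=\{z\in B_r\colon\ (L_{i\tau}+z)\cap\Lambda\subset X_i\ \hbox{ for all } i\le k\}
&&\hbox{(inner case)}.
\end{align*}
Let $z\in Z_{k-1}\setminus Z_k$ and $t=k\tau$. Choose a point $y\in\Lambda$ at
which the inclusion with $i=k$ fails. In the outer case $y\in X_k$ and
$y-z\in L_{t-\tau}\setminus L_t$. In the inner case $y\in X_{k-1}\setminus X_k$
and $y-z\in L_t$. Let $x_t(\theta)$ be a point of $\partial L_t$ nearest to
$y-z$. We call $y$ the \emph{exit point} and $\theta$ the \emph{exit normal} of
$z$. In both cases
\begin{equation}\label{near}
\sigma:=|y-z-x_t(\theta)|\le C\tau.
\end{equation}
In the outer case this follows from the bound on the speed. In the inner case we
apply Lemma \ref{slow}, for one step, to symmetric bodies about $y$ contained in
$L_t+z$. The ball of radius $\sigma$ gives $\sigma\le C\eps$, and then
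(\ref{box}) with $s=0$ gives $\sigma^{(d+1)/2}\le C\eps^d$.

To show that exit normals are rare, we need two standard facts. Let
$\mathcal X=SL_d(\R)/SL_d(\Z)$ be the space of lattices of covolume one, and let
$\mathfrak m$ be its invariant probability measure. For $s>0$ and
$p\in\R^{d-1}$ put
$$
g_sx=\bigl(s^{\frac1{d+1}}x',\ s^{-\frac{d-1}{d+1}}x_d\bigr),\qquad
U_px=(x',\ x_d-\langle p,x'\rangle).
$$
Then $g_sg_{s'}=g_{ss'}$ and $g_sU_pg_s^{-1}=U_{s^{-d/(d+1)}p}$.

\smallskip
(M) For Borel sets $\mathcal A,\mathcal B\subset\mathcal X$ one has
$\mathfrak m(\mathcal A\cap g_s^{-1}\mathcal B)\to
\mathfrak m(\mathcal A)\mathfrak m(\mathcal B)$ as $s\to\infty$ (see \cite{HM}).

\smallskip
(E) For every $\Gamma\in\mathcal X$ and every ball in $\R^{d-1}$, the images of
the normalized Lebesgue measure on this ball under $p\mapsto g_\eps U_p\Gamma$
converge weakly to $\mathfrak m$ as $\eps\to0$ (see \cite[\S2.2]{KM}).

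\begin{lemma}\label{rare}
For every $\beta>0$ there is $k_0$ such that, for all small $\eps$ and
$k_0\le k\le t_1/\tau$, the exit normals of the points of $Z_{k-1}\setminus Z_k$
can be covered by at most $\beta\tau^{-(d-1)/2}$ balls of radius $\sqrt\tau$
centered on the unit sphere.
\end{lemma}

\begin{proof}
Take $a>1$ in the outer case and $a<1$ in the inner case, so close to $1$ that
$b=ca^{(d-1)/(d+1)}$ lies on the same side of $c_*$ as $c$. Let $R',M,H_0,\eta$
be given by Lemma \ref{barrier}.

For each $(t_0,\theta_0)$ there is a linear map $f$ with $|\det f|=1$ such that,
near $fx_{t_0}(\theta_0)$ and for $t$ near $t_0$, the body $fL_t$ is the epigraph
of a function $w(x',t)$ with $\nabla w=0$ and $D^2w=aI$ at the base point. By
affine invariance, $\partial_tw=c(\det D^2w)^{1/(d+1)}$, which equals $b$ at that
point. Restrict the chart so that
$$
|\nabla w|\le1,\qquad \|D^2w-aI\|\le\eta_1,\qquad |\partial_tw-b|\le\eta_1,
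$$
where $\eta_1$ is small in terms of $\eta$ and $R'$. Finitely many relatively
compact parts of such charts cover $[0,t_1]\times S^{d-1}$, so it suffices to
treat one of them. In it, the slope $p=\nabla w$ at $fx_t(\theta)$ is a
bi-Lipschitz function of $\theta$ alone.

Let $z\in Z_{k-1}\setminus Z_k$ have exit point $y$ and an exit normal of slope
$p$. Let $H\in\mathcal S$, $H\ge H_0$, let $j$, $N$, $s_i$ be as in Lemma
\ref{barrier}, and suppose that $k\ge N$. Put
$$
\lambda=\sqrt{j\tau}=M(H\eps)^{d/(d+1)},\qquad \Psi(x)=D_\lambda^{-1}U_pf(x-y).
$$
Since $\eps D_\lambda^{-1}=H^{-1}D_M^{-1}g_{H\eps}$, we have
\begin{equation}\label{image}
\Psi(\Lambda)=H^{-1}D_M^{-1}g_{H\eps}U_pf\Z^d.
\end{equation}
Step $k-N+i$ corresponds to the time $k\tau+\lambda^2s_i$. By Taylor's formula
and (\ref{near}), the set $\Psi(L_{(k-N+i)\tau}+z)$ coincides in $B_{2R'}$ with
the epigraph of a function that differs from $a|x'|^2/2+bs_i$ by at most
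$$
(4R'^2+1)\eta_1+C/j+o(1).
$$
Here $o(1)\to0$ as $\eps\to0$ with $H$ fixed. By the choice of $\eta_1$, and
after enlarging $H_0$, this error is at most $\eta/2$ for small $\eps$.

Choose a neighborhood $V$ of the identity in $SL_d(\R)$ such that, for $g\in V$,
the map $\gamma=D_M^{-1}gD_M$ sends $B_{R'}$ into $B_{2R'}$ and satisfies
$|F_0\circ\gamma-F_0|\le\eta/2$ on $B_{R'}$. We claim that
\begin{equation}\label{avoid}
g_{H\eps}U_pf\Z^d\notin V\Z^d.
\end{equation}
Otherwise (\ref{image}) shows that, for one of these $\gamma$, the map
$\gamma^{-1}\Psi$ takes $\Lambda$ onto $\Gamma_{H,M}$ and $y$ to $0$. The sets
$$
Y_i=\gamma^{-1}\Psi(X_{k-N+i}),\qquad E_i=\gamma^{-1}\Psi(L_{(k-N+i)\tau}+z)
$$
then satisfy the hypotheses of Lemma \ref{barrier}, because $z\in Z_{k-1}$. That
lemma gives $y\notin X_k$ in the outer case and $y\in X_k$ in the inner case.
Both contradict the choice of $y$, and (\ref{avoid}) follows.

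Enlarge $H_0$ again, and choose an open neighborhood $V'$ of the identity with
$U_qV'\subset V$ for $|q|\le H_0^{-d/(d+1)}$. If $|\tilde p-p|\le\sqrt\tau$, then
$g_{H\eps}U_p=U_qg_{H\eps}U_{\tilde p}$ for such a $q$. So (\ref{avoid}) holds
with $\tilde p$ and $V'$ in place of $p$ and $V$. For $H_1\le\infty$ consider the
closed set
$$
\mathcal F(H_1)=\{\Gamma\in\mathcal X\colon\ g_H\Gamma\notin V'\Z^d
\ \hbox{ for all } H\in\mathcal S,\ H_0\le H<H_1\}.
$$
The set $\mathcal F(\infty)$ is disjoint from $g_H^{-1}(V'\Z^d)$ for arbitrarily
large $H$, and $\mathfrak m(V'\Z^d)>0$. By (M), it has measure zero. Hence, given
$\beta'>0$, we can fix a finite $H_1$ with $\mathfrak m(\mathcal F(H_1))<\beta'$.

Take $k_0\ge j(H_1,M)$. For small $\eps$ and $k\ge k_0$, the
$\sqrt\tau$-neighborhood of the set of slopes of exit normals is contained in
$$
\{\tilde p\colon\ |\tilde p|\le2,\ \ g_\eps U_{\tilde p}f\Z^d\in\mathcal F(H_1)\}.
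$$
By (E), this set has measure at most $C\beta'$ for small $\eps$. So the exit
normals in our chart are covered by $C\beta'\tau^{-(d-1)/2}$ balls of radius
$\sqrt\tau$. The charts and $C$ do not depend on $\beta'$, which completes the
proof.
\end{proof}

The next lemma is the mass estimate for the Gauss map. It holds for all normals,
whatever their arithmetic nature.

\begin{lemma}\label{mass}
There are constants $J$ and $C$ such that, for small $\eps$,
$J\le k\le t_1/\tau$ and every unit vector $\theta_1$, the points
$z\in Z_{k-1}\setminus Z_k$ whose exit normal is within $\sqrt\tau$ of $\theta_1$
form a set of outer measure at most $C\tau^{(d+1)/2}$.
\end{lemma}

\begin{proof}
Put $t=k\tau$. If $|\theta-\theta_1|\le\sqrt\tau$, then
$|x_t(\theta_1)-x_t(\theta)|\le C\sqrt\tau$ and
$$
0\le\langle x_t(\theta_1)-x_t(\theta),\theta_1\rangle
\le\langle x_t(\theta_1)-x_t(\theta),\theta_1-\theta\rangle\le C\tau.
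$$
By (\ref{near}), each of our points $z$ and its exit point $y$ satisfy
\begin{equation}\label{yz}
y-z\in x_t(\theta_1)+S(\theta_1,C\tau).
\end{equation}

Consider the outer case, and take two such pairs $(z_1,y_1)$, $(z_2,y_2)$. Since
$z_1,z_2\in Z_{k-1}$, all four points $y_i-z_l$ belong to $L_{t-\tau}$. By
(\ref{yz}),
$$
\langle y_1-z_2,\theta_1\rangle+\langle y_2-z_1,\theta_1\rangle
=\langle y_1-z_1,\theta_1\rangle+\langle y_2-z_2,\theta_1\rangle
\ge2h_{t-\tau}(\theta_1)-C\tau.
$$
So both $y_1-z_2$ and $y_1-z_1$ lie in a cap of $L_{t-\tau}$ of depth $C\tau$ in
the direction $\theta_1$. By (\ref{cap}), $z_1-z_2\in S(\theta_1,C\tau)$, and the
assertion follows.

In the inner case we look $J$ steps back. We have
$S(\theta_1,\sigma)\subset S(\theta,2\sigma)$ for $\sigma\ge\tau$. Hence
(\ref{box}) gives a constant $C_1$ such that, for any fixed $J\ge C_1$ and small
$\eps$, the body $B=S(\theta_1,J\tau/C_1)$ satisfies
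$y+B\subset L_{t-J\tau}+z$. Thus every exit point under consideration satisfies
\begin{equation}\label{back}
(y+B)\cap\Lambda\subset X_{k-J},\qquad y\notin P^JX_{k-J}.
\end{equation}
We may assume that there is at least one such point.

We first show that $\Lambda$ is fine compared with $B$. Let
$\lambda_1\le\cdots\le\lambda_d$ be the successive minima of $B$, attained at
linearly independent vectors $v_i\in\Lambda\cap\lambda_iB$. Let $\Sigma$ be the
span of $v_1,\ldots,v_{d-1}$. The section $B\cap\Sigma$ contains the points
$\pm v_i/\lambda_i$, $i<d$. By (\ref{back}) and Lemma \ref{slow} in dimension
$d-1$,
$$
\frac1{\lambda_1\cdots\lambda_{d-1}}
\le C\,\frac{\mathcal H^{d-1}(B\cap\Sigma)}{\det(\Lambda\cap\Sigma)}\le CJ^{d/2}.
$$
Minkowski's second theorem gives
$\lambda_1\cdots\lambda_d\le2^d\eps^d/|B|\le CJ^{-(d+1)/2}$. So
$\lambda_d\le CJ^{-1/2}$ with $C$ independent of $J$, and we fix $J$ such that
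$\lambda_d\le1/(2d)$. Each $x\in\R^d$ lies in a parallelepiped with edges $v_i$
and vertices in $\Lambda$, and these vertices belong to $x+\frac12B$. Therefore
$\frac12B\subset\conv(B\cap\Lambda)$. By (\ref{back}),
\begin{equation}\label{halfbox}
y+\tfrac12B\subset W:=\conv X_{k-J}.
\end{equation}
The symmetric body $(W-y)\cap(y-W)$ contains $\frac12B$. Since
$W\cap\Lambda=X_{k-J}$, Lemma \ref{slow} and (\ref{back}) show that its volume is
at most $CJ^{(d+1)/2}\eps^d\le C|B|$. Hence there is a constant $\rho$ such that
\begin{equation}\label{macbeath}
(W-y)\cap(y-W)\subset\rho B.
\end{equation}

It remains to see that the exit points form boundedly many clusters. We use the
pigeonhole argument for large angles from \cite{ES}. Let $\|\cdot\|$ be the norm
with unit ball $B$. Divide its unit sphere into $q=q(d,\rho)$ classes of diameter
at most $1/(4\rho)$. Suppose that there are more than $2^q$ exit points at mutual
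distances at least $2\rho$. Assign to each of them the set of classes of the
directions from it to the others. Two of them, $y_1$ and $y_2$, get the same set.
So there is $y_3\ne y_2$ among them for which
$$
e=\frac{y_3-y_2}{\|y_3-y_2\|}\quad\hbox{and}\quad
\tilde e=\frac{y_2-y_1}{\|y_2-y_1\|}
$$
belong to the same class. Then $y_2+2\rho e\in[y_2,y_3]\subset W$, and by
(\ref{halfbox})
$$
y_2-2\rho e=(y_2-2\rho\tilde e)+2\rho(\tilde e-e)\in[y_1,y_2]+\tfrac12B\subset W.
$$
This contradicts (\ref{macbeath}). Hence the exit points lie in at most $2^q$
translates of $2\rho B$. By (\ref{yz}), the points $z$ lie in at most $2^q$
translates of $S(\theta_1,C\tau)$.
\end{proof}

\begin{proposition}\label{compare}
Let $r>0$. For all small $\eps$ and all $k\le t_1/\tau$ the following holds.

{\rm(i)} If $c<c_*$ and $A\subset\Int L_0$, then $X_k\subset L_{k\tau}+B_r$.

{\rm(ii)} If $c>c_*$ and $L_0\subset\Int A$, then $X_k$ contains every
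$x\in\Lambda$ such that $x+B_r\subset L_{k\tau}$.
\end{proposition}

\begin{proof}
Decreasing $r$, we may assume that $A+B_{2r}\subset L_0$ in case (i) and
$L_0+B_{2r}\subset A$ in case (ii). Given $\beta>0$, take $k_0\ge J$ as in Lemma
\ref{rare}. For small $\eps$ we have $Z_{k_0}=B_r$. In case (i) this holds because
$k_0\tau\to0$. In case (ii) it follows from Lemma \ref{slow} applied to balls of
radius $r$. For $k>k_0$, Lemmas \ref{rare} and \ref{mass} give
$$
|Z_{k-1}\setminus Z_k|\le C\tau^{(d+1)/2}\cdot\beta\tau^{-(d-1)/2}=C\beta\tau,
$$
where $C$ does not depend on $\beta$. The total loss up to the time $t_1$ is at
most $C\beta t_1$, which is less than $|B_r|$ if $\beta$ is small. So some
$z\in B_r$ belongs to all the sets $Z_k$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First, $c_*>0$. Otherwise Proposition \ref{compare}(ii) applies, for every $c>0$,
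to the body $B_2$ and to concentric balls $L_t$ shrinking from radius $1$ to
radius $1/2$. The time $t_1$ is then proportional to $1/c$, and the origin
survives $\lfloor t_1/\tau\rfloor$ steps. For small $c$ this contradicts Lemma
\ref{fast}.

Now let $A$ be any convex body, and let $\delta>0$ be small. For the lower bound
on $\ell$ take
$$
c=(1+\delta)c_*,\qquad L_t=A_{\delta+ct},\qquad \delta+ct_1=t_A-\delta.
$$
Choose $r$ such that $u$ changes by at most $\delta$ over distances at most $r$.
If $x\in\Lambda$ and $0\le ck\tau\le u(x)-2\delta$, then $k\tau\le t_1$ and
$x+B_r\subset L_{k\tau}$. By Proposition \ref{compare}(ii), $x\in X_k$ for small
$\eps$. Thus
\begin{equation}\label{lower}
(1+\delta)c_*\tau(\ell(x)+1)\ge u(x)-2\delta,\qquad x\in A\cap\Lambda.
\end{equation}

For the upper bound put $\lambda=1+\delta$, $c'=c_*\lambda^{-2}$, and
$$
L_t=x_A+\lambda(A_{t_0+c't}-x_A),\qquad t_0+c't_1=t_A-\delta,
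$$
where $t_0\in(0,\delta)$ is so small that $A\subset\Int L_0$. This family moves
with the constant $c=c'\lambda^{2d/(d+1)}<c_*$. We apply Proposition
\ref{compare}(i) with $r=\delta$. Below, $\omega(\delta)$ denotes quantities
independent of $\eps$ and $x$ which tend to zero with $\delta$. Let
$k_1=\lfloor t_1/\tau\rfloor$, $x\in A\cap\Lambda$ and $k=\min(\ell(x),k_1)$.
Then $x$ is within $\omega(\delta)$ of $A_{t_0+c'k\tau}$, so
$u(x)\ge c'k\tau-\omega(\delta)$. The set $X_{k_1}$ lies in a ball of radius
$\omega(\delta)$, so $\tau(\ell(x)-k)\le\omega(\delta)$ by Lemma \ref{fast}.
Hence, for small $\eps$,
$$
c_*\lambda^{-2}\tau\,\ell(x)\le u(x)+\omega(\delta).
$$
Together with (\ref{lower}) this proves (\ref{conv}) with $c_d=c_*$.

Finally, let $c_d\tau k\to t\in[0,t_A)$. For each $\delta>0$ and small $\eps$,
(\ref{conv}) gives
$\Lambda\cap\{u\ge t+\delta\}\subset X_k\subset A\cap\{u\ge t-\delta\}$. This
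implies $\conv X_k\to A_t$.
\end{proof}

Relation (\ref{conv}) determines $c_d$, while $c_*$ was an arbitrary limit point
of the bounded sequence $c(H)$. Therefore
\begin{equation}\label{constant}
c_d=\lim_{H\to\infty,\ H\ {\rm even}}v_HH^{(d-1)/(d+1)}.
\end{equation}

\begin{example}
Let $d=2$ and $c_g=(\pi^2/(2\zeta(3)))^{1/3}=1.6012\ldots$. It is proved in
\cite{RRS} that $\lfloor c_gt\eps^{-4/3}\rfloor$ steps of peeling of $\eps\Z^2$
raise the parabola $x_2=x_1^2/2$ by $t+o(1)$ as $\eps\to0$. Take $\eps=1/H$. By
Lemma \ref{periodic} and (\ref{constant}), $|c_2c_gt-t|\le C$ for all $t>0$.
Hence
$$
c_2=\bigl(2\zeta(3)/\pi^2\bigr)^{1/3}.
$$
So, for every planar convex body, the layer with number $c_gt\eps^{-4/3}$
converges to the affine curve shortening flow at time $t$. This agrees with the
experimental value $1.6$ in \cite{EHN}.
\end{example}

\section{Unbounded sets}

The conjecture in \cite{EHN} is also stated for unbounded regions. We reduce this
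case to Theorem \ref{main}.

Let $A$ be a closed unbounded convex set with interior points. As in \cite{LT},
its flow is defined by exhaustion: $A_t$ is the closure of the increasing union
$\bigcup_R(A\cap B_R)_t$. Since $A$ contains ellipsoids of arbitrarily large
volume, the extinction time of $A\cap B_R$ tends to infinity with $R$. We keep
the notation $X_k=P^k(A\cap\Lambda)$.

\begin{theorem}\label{unbounded}
If $\eps\to0$ and $c_d\tau k\to t\ge0$, then $\conv X_k\to A_t$ locally in the
Hausdorff sense. That is, every point of $A_t$ is a limit of points of
$\conv X_k$, and every limit point of such points belongs to $A_t$.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem \ref{main} for $A\cap B_R$ and the
monotonicity of $P$. For the second, choose an interior point of one of the
bodies $(A\cap B_R)_t$. To simplify the notation we write it as $0$. Then
$B_\rho\subset\conv X_k\subset A$ for some $\rho>0$ and all small $\eps$.

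Fix $\lambda\in(1,2)$ and $t_2>0$, and put $A'=\lambda(A\cap B_R)$,
$X_i'=P^i(A'\cap\Lambda)$. We claim that, for large $R$ and small $\eps$,
\begin{equation}\label{dominate}
X_i\cap B_R\subset X_i',\qquad i\le t_2/\tau.
\end{equation}
Let $\kappa=(\lambda-1)/3$. If $x\in A\cap B_R$, then by convexity
$x+[-\kappa x,\kappa x]+B_{2\kappa\rho}\subset A'$. So each point of
$x+B_{\kappa\rho}$ is the center of a symmetric body in $A'$ of volume at least
$\kappa|x|(\kappa\rho)^{d-1}/C$. By Lemma \ref{slow}, there is $R_0$, independent
of $R$ and of small $\eps$, such that
\begin{equation}\label{annulus}
(x+B_{\kappa\rho})\cap\Lambda\subset X_i'\quad
\hbox{if } x\in A,\ R_0\le|x|\le R,\ i\le t_2/\tau.
\end{equation}
Take $R>R_0$ and argue by induction on $i$. Let $x\in X_{i+1}\cap B_R$, where
$i+1\le t_2/\tau$, and suppose that $x\notin X'_{i+1}$. Then $x\in X_i'$, and
some closed half-space $\Pi$ meets $X_i'$ only at $x$. It contains another point
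of $X_i$, which lies outside $B_R$ by the inductive hypothesis. So $A\cap\Pi$
contains a point $x_1$ with $|x_1|=R$. For small $\eps$ the set
$(x_1+B_{\kappa\rho})\cap\Pi$ contains more than one point of $\Lambda$. By
(\ref{annulus}) these points belong to $X_i'$, a contradiction. This proves
(\ref{dominate}).

Now let $x$ be a limit of points of $\conv X_k$ along a sequence $\eps\to0$, and
let $0<s<1$. Along this sequence $\conv X_k$ eventually contains the ball of
radius $s\rho/2$ about $(1-s)x$. By Lemma \ref{slow}, there is $\sigma>0$,
depending only on $s\rho$ and $d$, such that the lattice points nearest to
$(1-s)x$ belong to $X_i$ with $i=\lfloor(t+\sigma)/(c_d\tau)\rfloor$. Take
$t_2=(t+\sigma)/c_d$. For $\lambda$ close to $1$ and large $R$, (\ref{dominate})
and Theorem \ref{main} yield
$$
(1-s)x\in A'_{t+\sigma}=\lambda(A\cap B_R)_{\lambda^{-2d/(d+1)}(t+\sigma)}
\subset\lambda A_t.
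$$
Letting $\lambda\to1$ and then $s\to0$, we obtain $x\in A_t$.
\end{proof}

\section{Gauss maps and the number of layers}

Here $A$ is again a convex body. We first return to the transport of measures.
The function $\varphi=t_A-u$ has convex sub-level sets. Let ${\rm n}$ be their
Gauss map, and put $T=\varphi\cdot{\rm n}$, $T(x_A)=0$. Then $T$ is a
diffeomorphism of $\Int A\setminus\{x_A\}$ onto $\{0<|y|<t_A\}$. So it takes the
normalized Lebesgue measure $\mu$ on $A$ to a measure $\nu$ equivalent to
Lebesgue measure on $B_{t_A}$, and it is the Gauss transport of $\mu$ to $\nu$ in
the sense of \cite{BK}.

For $x\in A\cap\Lambda$, let ${\rm n}_\eps(x)$ be any outer unit normal to a
hyperplane supporting $\conv X_{\ell(x)}$ at its vertex $x$, and put
$$
T_\eps(x)=\bigl(t_A-c_d\tau\ell(x)\bigr)\,{\rm n}_\eps(x).
$$

\begin{corollary}
For every compact set $E\subset\Int A$ one has
$\max_{E\cap\Lambda}|T_\eps-T|\to0$ as $\eps\to0$. The images under $T_\eps$ of
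the uniform probability measures on $A\cap\Lambda$ converge weakly to $\nu$.
\end{corollary}

\begin{proof}
Let $x_\eps\in E\cap\Lambda$, $x_\eps\to x$ and ${\rm n}_\eps(x_\eps)\to\theta$
along a sequence. By (\ref{conv}), $c_d\tau\ell(x_\eps)\to u(x)$. If $x=x_A$,
then $T_\eps(x_\eps)\to0$. Otherwise $\conv X_{\ell(x_\eps)}\to A_{u(x)}$, so
$\theta$ is an outer normal to $A_{u(x)}$ at $x$. The boundary of this body is
smooth, hence $\theta={\rm n}(x)$. Since $T$ is continuous on $\Int A$, the first
assertion follows. The second follows from the first, because the uniform
measures converge weakly to $\mu$ and $\mu(\partial A)=0$.
\end{proof}

\begin{corollary}
Let $\mathcal N(\eps)$ be the number of layers of $A\cap\eps\Z^d$. Then
$$
\lim_{\eps\to0}\eps^{2d/(d+1)}\mathcal N(\eps)=\frac{t_A}{c_d}
\ge\frac{d+1}{2d\,c_d}\Bigl(\frac{|A|}{|B_1|}\Bigr)^{2/(d+1)},
$$
with equality exactly for ellipsoids. In particular, the number of layers of
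$\{1,\ldots,N\}^d$ is asymptotic to $c_d^{-1}t_{[0,1]^d}\,N^{2d/(d+1)}$.
\end{corollary}

\begin{proof}
The value of the limit is given by (\ref{conv}), since
$\mathcal N(\eps)=1+\max\ell$ and $\max u=t_A$. The affine isoperimetric
inequality \cite[\S10.5]{Sch} states that
$$
-\frac d{dt}|A_t|=\int_{\partial A_t}K^{1/(d+1)}\,d\mathcal H^{d-1}
\le d\,|B_1|^{2/(d+1)}|A_t|^{(d-1)/(d+1)},
$$
with equality exactly for ellipsoids. Integration over $(0,t_A)$ gives the lower
bound. Equality holds precisely when all the bodies $A_t$ are ellipsoids, that
is, when $A$ is one.
\end{proof}

\begin{remark}
By affine invariance, all our results hold with the same constant $c_d$ for every
lattice of covolume one. Andrews \cite{And} proved that the rescaled bodies $A_t$
converge to an ellipsoid as $t\to t_A$. For a cube this ellipsoid is a ball, by
symmetry. Thus the layers of a large cubic grid become round, in the sense of the
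iterated limit $\eps\to0$, $t\to t_A$.
\end{remark}

\begin{remark}
The proof gives no rate of convergence in (\ref{conv}). For $d\ge3$ we know no
expression for $c_d$ more explicit than (\ref{constant}).
\end{remark}

\end{document}
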